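\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,parskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ind}{Ind}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
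\newtheorem{lem}{Lemma}

\begin{document}

\title{Quantum dynamics of matrices constrained to commute:\\ the BMN model at strong coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the Berenstein--Maldacena--Nastase model of nine $N\times N$ matrices, whose potential forces the matrices to commute as the coupling grows. For every $N$, we prove that its Hamiltonian converges in the norm resolvent sense, at a power rate, to that of a gas of free particles in a harmonic trap. There is one species of particle for each zero-energy bound state of the massless models. The spectrum, the dynamics and the thermal partition function converge as well. Given the recent theorem that these bound states are unique, the limit is the spectrum of eleven-dimensional supergravity on the plane wave. We also obtain a closed formula for the full Witten index at every coupling.
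\end{abstract}

\section{Introduction}

The matrix model of Berenstein, Maldacena and Nastase \cite{BMN} is conjectured to describe M-theory on a plane wave. Its wave functions depend on nine $N\times N$ matrices $Z=(Z_1,\dots,Z_9)$, and their evolution is generated by a Hamiltonian of the form
\[
H_\lambda=H_{\rm osc}+\lambda^2H_1+\lambda^4W,\qquad W(Z)=\sum_{i<j}\big|[Z_i,Z_j]\big|^2 .
\]
Here $H_{\rm osc}$ is a supersymmetric harmonic oscillator and $H_1$ collects the cubic interactions. The model is a mass deformation of the BFSS model \cite{dWHN,BFSS}. Perturbation theory applies for small $\lambda$. Gravity is expected to appear for large $\lambda$, and this is the limit that we study.

For large $\lambda$, the potential $\lambda^4W$ pushes $Z$ towards the set $\Sigma$ of commuting tuples. Up to conjugation, a commuting tuple is a configuration of $N$ points in $\R^9$, its joint eigenvalues. The obvious guess for the limit is therefore a system of $N$ particles in a harmonic trap. Supergravity predicts more. It has a graviton multiplet for every light-cone momentum $n\ge1$, so there should be a sector of free particles for every partition of $N$. Does the spectrum of $H_\lambda$ converge to this larger spectrum, with the right multiplicities and with nothing else?

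We answer this question by determining the limit for every $N$. The additional sectors come from the singularities of $\Sigma$. A group of $n$ eigenvalues can remain at a single point, and the matrices that describe the group then occupy a zero-energy state of the $SU(n)$ BFSS model. We show that such groups move as free particles, that they obey the usual statistics, and that they account for all states of bounded energy. By a recent preprint of OpenAI \cite{O}, there is exactly one zero-energy state for each $n$. With this count, our limit is precisely the supergravity spectrum.

The closest work is that of Komatsu, Martina, Penedones, Suchel, Vuignier and Zhao \cite{K}. They derived the Hamiltonian of $N$ trapped particles by a formal strong coupling expansion, and observed that the supergravity spectrum \cite{KY} results if bound states are assumed in addition. Earlier information at strong coupling came from protected multiplets \cite{DSV}. Chang \cite{Ch} wrote the Witten index as a sum of matrix integrals over the vacua of the weakly coupled model, and found an entropy of order $N^2$ in the sector of the trivial vacuum. We compute the full index in closed form, and find that this growth is absent from it.

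Our method comes from de Oliveira's analysis of a particle constrained to a surface \cite{dO}, which builds on Froese and Herbst \cite{FH}. One moves the problem to the normal bundle, removes a component by a gauge transformation, dilates the normal variables to exhibit a fast oscillator, and controls the remainder by energy bounds. In those papers the constraint set is a smooth compact manifold. Here we apply the method to each stratum of $\Sigma$ and connect the strata by induction on $N$.

For the massless model, the normal oscillators were used by de Wit, L\"uscher and Nicolai \cite{dWLN}. That the effective supercharge is free when all eigenvalues are far apart was shown in \cite{FGHHY,HH,LY}. Counting bound states through a mass deformation goes back to \cite{PR}. Recently, Qi \cite{Q} proved asymptotic completeness for the BFSS model, also by induction on the size of the blocks. We know \cite{O} and \cite{Q} only through their abstracts, and our estimates for the massless model, or qualitative forms of the limit, may have counterparts there. Our proofs use neither paper. We quote \cite{O} only to evaluate the multiplicities in our theorems.

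Theorems \ref{t:main} and \ref{t:index} are stated in Section \ref{s:main}. In Section \ref{s:coord} we expand the supercharge near a stratum, and in Section \ref{s:transfer} we use the expansion to transfer states to smaller matrices. Sections \ref{s:energy} and \ref{s:conc} contain the bounds obtained by induction. They are put together in Section \ref{s:proof}.

\section{Main result and method of proof}\label{s:main}

We begin with the fermions. Let $\gamma^1,\dots,\gamma^9$ be real symmetric anticommuting $16\times16$ matrices with square one. For a real Euclidean space $V$, let $\cF(V)=\Lambda(\C^8\otimes V)$, where $\C^8$ is $\R^{16}$ with the complex structure $\gamma^8\gamma^9$. For $v\in\R^{16}\otimes V$, let $c(v)$ be the sum of the corresponding creation and annihilation operators, so that $c(v)^2=|v|^2$. The groups $O(V)$ and $\Spin(9)$ have commuting actions on $\cF(V)$. The rotation by $\phi$ in the $(8,9)$-plane multiplies the Fock vacuum $\mathbf 1$ by $e^{\pm2i\phi\dim V}$, and the rotation by $2\pi$ is the fermion parity. All tensor products are graded.

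For an antisymmetric operator $A$ on $\R^{16}\otimes V$, set
\[
\Theta(A)=-\frac i2\sum_f c(f)\,c(Af),
\]
where $f$ runs over an orthonormal basis. The lowest eigenvalue of $\Theta(A)$ is $-\frac12\tr|A|$. If $A$ is invertible, this eigenvalue is simple, and its eigenvector $\Omega$ is characterized by
\begin{equation}\label{vac}
c(v)\Omega=ic(\cI v)\Omega\quad\text{for all }v,\qquad \cI=A|A|^{-1}.
\end{equation}
Two such vectors have nonzero overlap if the sum of their complex structures $\cI$ is invertible.

Let $\fg$ be the Lie algebra of a compact group of unitary matrices, with $\langle a,b\rangle=-\tr(ab)$. Let $\cH(\fg)$ be the space of gauge invariant functions in $L^2(\fg^9;\cF(\fg))$, where the group acts by conjugation. Set
\[
F(Z)=([Z_i,Z_j])_{i<j},\qquad W=|F|^2,\qquad M(Z)=\langle[Z_1,Z_2],Z_3\rangle .
\]
Given a unit vector $\eps\in\R^{16}$, write $\hat c(v)=c(\sum_i\gamma^i\eps\otimes v_i)$ for $v\in\fg^9$. With $\{e_\mu\}$ an orthonormal basis of $\fg^9$, the BFSS supercharge and Hamiltonian are
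\begin{gather*}
Q_\eps=-i\sum_\mu\hat c(e_\mu)\partial_\mu+c(w),\qquad w(Z)=\sum_{i<j}\gamma^i\gamma^j\eps\otimes[Z_i,Z_j],\\
H=-\Delta+W+H_F,\qquad H_F=\Theta\Big(\sum_i\gamma^i\otimes\ad Z_i\Big).
\end{gather*}
We have $Q_\eps^2=H$ on invariant functions, and $\frac1{16}\sum_\eps Q_\eps^2=H$ on all functions \cite{dWHN}. Sums over $\eps$ run over an orthonormal basis. The operator $Q_\eps$ and its powers are essentially self-adjoint on $C_0^\infty$ \cite{C}. We denote by $\cK_n$ the kernel of $H$ in $\cH(\su(n))$, with $\cK_1=\C$.

Let $\Gamma=\gamma^1\gamma^2\gamma^3$, and let $m_i=2$ for $i\le3$ and $m_i=1$ for $i\ge4$. The BMN Hamiltonian is the Friedrichs extension, in $\cH(\fu(N))$, of
\[
\boxed{H_\lambda=-\Delta+\sum_im_i^2|Z_i|^2+\tfrac32\Theta(\Gamma)+\lambda^2(H_F+12M)+\lambda^4W.}
\]
In terms of the mass parameter $\mu$ of \cite{BMN}, the unit of energy is $\mu/12$ and $\lambda^2$ is proportional to $\mu^{-3/2}$. Set $L=\lambda^{2/3}$. After the unitary dilation that replaces $Z$ by $Z/L$, we have
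\begin{equation}\label{scaled}
H_\lambda=L^2H+12M+L^{-2}\sum_im_i^2|Z_i|^2+\tfrac32\Theta(\Gamma)=\frac1{16}\sum_\eps D_\eps^2,
\end{equation}
where
\[
D_\eps=LQ_\eps+L^{-1}b_\eps(Z),\qquad b_\eps(Z)=c\Big(\sum_im_i\Gamma\gamma^i\eps\otimes Z_i\Big).
\]

We next describe the limit. Let $\pi=(n_1,\dots,n_k)$ be a partition of $N$. Write the corresponding algebra of block diagonal matrices as $\fh=\fz\oplus\fs$, where $\fz$ is the center and $\fs=\bigoplus_a\su(n_a)$. Let $G_\pi$ be the group generated by the block diagonal unitaries and the permutations of blocks of equal size. We define
\[
\cG_\pi=\big(L^2(\fz^9;\cF(\fz))\otimes\cK_{n_1}\otimes\dots\otimes\cK_{n_k}\big)^{G_\pi},\qquad \cG=\bigoplus_\pi\cG_\pi .
\]
The limit Hamiltonian acts on the first factor of $\cG_\pi$, whose variable is $x\in\fz^9$:
\[
\boxed{H_\infty=-\Delta_x+\sum_im_i^2|x_i|^2+\tfrac32\Theta(\Gamma).}
\]
This is a sum of $k$ copies of the BMN Hamiltonian $h$ for $N=1$. Thus $\cG$ is the part with $\sum n_a=N$ of the graded symmetric Fock space over $\bigoplus_n\cH(\fu(1))\otimes\cK_n$, and $H_\infty$ is the second quantization of $h$.

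\begin{thm}\label{t:main}
The spaces $\cK_n$ are finite dimensional. For every $N$ there are positive constants $\kappa$, $C$, $\lambda_0$ and contractions $J_\lambda:\cG\to\cH(\fu(N))$, commuting with rotations, such that for $\lambda>\lambda_0$,
\begin{equation}\label{main}
\begin{gathered}
\big\|(H_\lambda+1)^{-1}-J_\lambda(H_\infty+1)^{-1}J_\lambda^*\big\|\le C\lambda^{-\kappa},\\
\big\|(1-J_\lambda^*J_\lambda)(H_\infty+1)^{-1/2}\big\|\le C\lambda^{-\kappa}.
\end{gathered}
\end{equation}
Moreover, the following holds.
\begin{enumerate}[\rm(i)]
\item The eigenvalues $E_j(\lambda)$ of $H_\lambda$ and $E_j$ of $H_\infty$, in increasing order and counted with multiplicity, satisfy $|(E_j(\lambda)+1)^{-1}-(E_j+1)^{-1}|\le C\lambda^{-\kappa}$ for all $j$.
\item For all $t\in\R$,
$\|(e^{-itH_\lambda}J_\lambda-J_\lambda e^{-itH_\infty})(H_\infty+1)^{-2}\|\le C(1+|t|)\lambda^{-\kappa}$.
\item For all $t>0$, $|\Tr e^{-tH_\lambda}-\Tr e^{-tH_\infty}|\le C_t\lambda^{-\kappa}$.
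\end{enumerate}
\end{thm}

The map $J_\lambda$ is explicit: up to dilations it is given by \eqref{JL}. The exponent $\kappa$ comes from \L ojasiewicz inequalities, and we do not expect it to be optimal.

The main theorem of \cite{O} states that $\dim\cK_n=1$ for all $n$. Then $\cK_n$ is rotation invariant, hence even. The operator $h$ has three bosonic modes of energy $4$, six of energy $2$, and eight fermionic modes of energy $3$. So (iii) gives, for $0<s<1$ and as a formal series in $p$,
\[
1+\sum_{N\ge1}p^N\lim_{\lambda\to\infty}\Tr s^{H_\lambda}=\prod_{n\ge1}\frac{\prod_{E\text{ odd}}(1+p^ns^E)^{d_E}}{\prod_{E\text{ even}}(1-p^ns^E)^{d_E}},
\]
where $\sum_Ed_Es^E=(1+s^3)^8(1-s^4)^{-3}(1-s^2)^{-6}$. This is the partition function of the supergravity gas.

Our second result concerns all couplings. We need two consequences of the BMN superalgebra \cite{BMN,DSV}. Let $\Lambda_0,\dots,\Lambda_3$ be the angular momenta in the planes $(1,2)$, $(4,5)$, $(6,7)$, $(8,9)$. For suitable orientations of these planes there is a unit spinor $\eps$ such that $D_\eps$ commutes with $\nu_l=\Lambda_0+\Lambda_l$ for $l=1,2,3$, and
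\begin{equation}\label{alg}
D_\eps^2=H_\lambda-4\Lambda_0-2(\Lambda_1+\Lambda_2+\Lambda_3),\qquad 4|\Lambda_0|\le H_\lambda .
\end{equation}
The Witten index $\Ind_N(y)$ is the formal series in $y=(y_1,y_2,y_3)$ whose coefficient of $y^\nu$ is the number of even minus the number of odd zero modes of $D_\eps$ with charges $\nu$. For $N=1$, four bosonic and three fermionic modes contribute, and
\[
\Ind_1(y)=\frac{(1-y_1y_2)(1-y_1y_3)(1-y_2y_3)}{(1-y_1)(1-y_2)(1-y_3)(1-y_1y_2y_3)} .
\]

\begin{thm}\label{t:index}
Let $\iota_n=\dim\cK_n^{\rm even}-\dim\cK_n^{\rm odd}$. For every $\lambda>0$,
\[
1+\sum_{N\ge1}p^N\Ind_N(y)=\exp\Big(\sum_{l,n\ge1}\frac{\iota_n\,p^{nl}}{l}\,\Ind_1(y_1^l,y_2^l,y_3^l)\Big).
\]
\end{thm}

By \cite{O} we have $\iota_n=1$. There are at most $2^N$ partitions of $N$, and at most $8(j+1)^4$ one-particle zero modes of total degree up to $j$. Hence the coefficients of $\Ind_N$ of total degree $j$ are bounded by $(2j+2)^{4N}$. For $j$ of order $N^2$, this is only $\exp(O(N\log N))$.

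The proof of Theorem \ref{t:main} goes as follows. We work with the supercharges, since they are of first order. In the units of \eqref{scaled}, a state of bounded energy lives at distances of order $L$, and $Q_\eps$ is of order $1/L$ on it. Near a stratum of $\Sigma$, we put the off-diagonal blocks in the ground state of the normal oscillator. This reduces $Q_\eps$ to the supercharge of the diagonal blocks, with an error smaller than $1/L$ by a power. It remains to show that groups of eigenvalues of a size between $1$ and $L$ are improbable. This follows from a Hardy inequality for the BFSS model. The Hardy inequality for $N$ follows in turn from the limit theorem away from the origin, which involves only smaller blocks.

\section{Coordinate expressions}\label{s:coord}

From now on we use the units of \eqref{scaled}, and $Q$ is one of the $Q_\eps$. The algebra $\fg$ is $\fu(N)$ or $\su(N)$. In the second case, $\fh$ and $\fz$ stand for their traceless parts. We write $\|u\|_Q=\|u\|+\|Qu\|$ and $\langle Z\rangle=(1+|Z|^2)^{1/2}$. We fix a smooth function $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$.

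For a real invariant Lipschitz function $f$, we have $[Q,f]=-i\hat c(\nabla f)$, and $\hat c(v)^2=|v|^2$. Thus, if $\sum f_j^2=1$,
\begin{equation}\label{ims}
\sum_j\|Qf_ju\|^2=\|Qu\|^2+\sum_j\||\nabla f_j|u\|^2 .
\end{equation}
Since $H_F$ is linear in $Z$,
\begin{equation}\label{basic}
\|\nabla u\|^2+\|Fu\|^2\le\|Qu\|^2+C\int|Z||u|^2 .
\end{equation}
Finally, there is $\alpha\in(0,\frac14]$ such that, in each of the finitely many algebras that we meet,
\begin{equation}\label{loj}
\dist(Z,\{F=0\})\le C|Z|^{1-2\alpha}|F|^\alpha,\qquad |M|\le C|Z|^{1-2\alpha}|F|^{1+\alpha}.
\end{equation}
By homogeneity it suffices to consider the unit sphere. There, the first bound is the \L ojasiewicz distance inequality \cite{BM}. The second follows from $|\nabla M|\le|F|$ and the gradient inequality $|M|\le C|\nabla M|^{1+\alpha}$. The latter holds near the zeros of $M$ by \cite{BM}, and elsewhere because $Z\cdot\nabla M=3M$.

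\subsection{Tubes and partition of unity}

A point $x\in\fz^9$ is given by $k$ vectors $x_a\in\R^9$, one for each block. Let $d=d(x)=\min_{a<b}|x_a-x_b|$, with $d=\infty$ if $k=1$. The orthogonal complement of $\fh$ is $\fm=\bigoplus_{a<b}\fm_{ab}$. On $\fm_{ab}$ we have $\ad x_i=(x_a-x_b)_iI_{ab}$, where $I_{ab}=-I_{ba}$ is a complex structure.

Let $\Sigma_\pi$ be the manifold of conjugates of points $x$ with $d(x)>0$. Its tangent space at $x$ is $\fz^9\oplus[\fm,x]$. Its normal space is $\fs^9\oplus N_x$, where
\[
N_x=\bigoplus_{a<b}(x_a-x_b)^\perp\otimes\fm_{ab}.
\]
Let $S_\pi$ be the set of points
\[
\boxed{Z=X+Y,\qquad X=x+\xi,\qquad \xi\in\fs^9,\quad Y\in N_x,\quad |\xi|,|Y|<\delta d(x),}
\]
and let $T_\pi$ be the set of their conjugates. The constant $\delta>0$ is small and depends only on $N$.

\begin{lem}[Tubes]\label{l:tube}
{\rm(i)} Two commuting tuples with $d\ge\ell$, at distance $t<\ell/2$ from each other, lie in the same $\Sigma_\pi$, and their values of $d$ differ by at most $2t$.

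{\rm(ii)} The set $T_\pi$ is open, and conjugation gives a diffeomorphism from $U(N)\times_{G_\pi}S_\pi$ onto $T_\pi$.
\end{lem}

\begin{proof}
For commuting tuples $x$, $x'$ with joint eigenprojections $P_a$, $P_b'$,
\begin{equation}\label{hw}
|x-x'|^2=\sum_{a,b}|x_a-x_b'|^2\tr(P_aP_b').
\end{equation}
As in the Hoffman--Wielandt theorem, Birkhoff's theorem shows that the joint eigenvalues, with multiplicity, can be paired at distances at most $|x-x'|$. This gives (i).

Let $x,x'\in\Sigma_\pi$ and $v=x'-x$. We claim that the component of $v$ normal to $\Sigma_\pi$ at $x$ is at most $C|v|^2/d(x)$. We may assume $x\in\fz^9$ and $|v|\le d/4$, and label the eigenvalues so that $|x_a'-x_a|\le|v|$. The $N_x$-component is bounded as claimed because $[x_i,v_j]-[x_j,v_i]=-[v_i,v_j]$, and the left-hand side has norm at least $d$ times this component. Up to a scalar, the $a$th diagonal block of $x'$ is $i\sum_{b\ne a}(x_b'-x_a')P_aP_b'P_a$. So \eqref{hw} bounds the $\fs^9$-component.

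The claim bounds the second fundamental form of $\Sigma_\pi$ by $C/d$, so the normal exponential map is a local diffeomorphism on normal vectors shorter than $2\delta d$. If $x+n=x'+n'$ for two such vectors, then $|v|^2=\langle n-n',v\rangle\le C\delta|v|^2$, and $v=0$. This proves (ii).
\end{proof}

Suppose that $\fg=\su(N)$. The unit sphere is covered by the open cones $\{F\ne0\}$ and $T_\pi$ with $k\ge2$. Multiplying an invariant partition of unity on the sphere by a dyadic one in $|Z|$, we obtain
\begin{equation}\label{pu}
\chi_0^2+\sum_{j\ge1}\chi_j^2=1,\qquad \sum_{j\ge0}|\nabla\chi_j|^2\le C\langle Z\rangle^{-2}.
\end{equation}
Here $\chi_0$ has compact support. Every other $\chi_j$ is supported in a shell $R_j/4\le|Z|\le R_j$ with $R_j$ large. Its support lies either in $\{|F|\ge R_j^2/C\}$, in which case we call it \emph{forbidden}, or in $T_\pi\cap\{d\ge R_j/C\}$ for some $\pi$ with $k\ge2$.

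\subsection{Supercharges}

Let $k\ge2$, let $\beta>0$ be small, and let $R$ be large. We work in
\[
T_\pi(R)=T_\pi\cap\{d(x)\ge R^{1-\beta},\ |x|\le R\}.
\]
Until the end of Section \ref{s:transfer}, the symbols $\lesssim$ and $O(\cdot)$ hide a factor $C_\beta R^{C\beta}$, where the constant in the exponent depends only on $N$.

We restrict invariant functions to $S_\pi$ and multiply them by the square root of the Jacobian in Lemma \ref{l:tube}. This identifies them unitarily with $G_\pi$-invariant functions in $L^2(S_\pi,dX\,dY)$. We denote by $\nabla$ the derivative in $X$ for the connection on $N_x$ given by orthogonal projection, and by $\partial_Y$ the derivative along the fiber.

At $Z\in S_\pi$, every $v\in\fg^9$ has a unique decomposition $v=\tau_v+[z_v,Z]$, with $\tau_v$ tangent to $S_\pi$ and $z_v\in\fm$. At $\xi=Y=0$ this decomposition is orthogonal. In general, the linear map to be inverted is perturbed by a term linear in $(\xi,Y)$, of relative size $C(|\xi|+|Y|)/d$. At $Y=0$ it respects the splitting $\fh^9\oplus\fm^9$, and we write
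\[
v_\fm=p\,v_\fm+[z_v^0,X],\qquad p\,v_\fm\in N_x .
\]
The Neumann series gives
\begin{equation}\label{tau}
\tau_v=\nabla_{v_\fh}+\partial_{pv_\fm}+O(|Y|/R)(\nabla,\partial_Y),\qquad z_v=z_v^0+O(|Y|/R^2),
\end{equation}
with $z_v^0=O(1/R)$. Each derivative of the coefficients gains a factor $O(1/R)$, and the logarithmic derivative of the Jacobian is $O(1/R)$.

On invariant functions, $\partial_v=\tau_v-\frac i2\Theta(\ad z_v)$. Write $\tau_\mu$, $z_\mu$ for $v=e_\mu$, and let $\cL_\tau=\tau+\frac12\divv\tau$. Then
\begin{equation}\label{Qslice}
\boxed{Q=-i\sum_\mu\hat c(e_\mu)\cL_{\tau_\mu}-\frac14\sum_\mu\big\{\hat c(e_\mu),\Theta(\ad z_\mu)\big\}+c(w).}
\end{equation}
Indeed, the two sides differ by an anti-Hermitian multiplication operator, and both are symmetric operators on $G_\pi$-invariant functions. We always choose each $e_\mu$ in $\fz^9$, $\fs^9$ or $\fm^9$.

\subsection{The normal oscillator}

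Let $A_i$ be the restriction of $\ad X_i$ to $\fm$, and set
\[
A=\sum_i\gamma^i\otimes A_i,\qquad \omega=\Big(-\sum_iA_i^2\Big)^{1/2},\qquad B_{ij}=\omega\delta_{ij}+A_i\omega^{-1}A_j .
\]
These operators, and $p$, are direct sums over the pairs $a<b$. At $\xi=0$, both $|A|$ and $B|_{N_x}$ equal $|x_a-x_b|$ on the summand $ab$. So for small $\delta$, $A$ is invertible and $B$ is positive on $N_x$. Let $g_X(Y)$ be the normalized multiple of $\exp(-\frac12\langle Y,BY\rangle)$ in $L^2(N_x)$. Let $\Omega_X\in\cF(\fm)$ be the normalized ground state of $\Theta(A)$.

The phase of $\Omega_X$ determines the statistics of the limit particles. We fix it as follows. The complex structures $\gamma^9\otimes I_{ab}$ and $\gamma^8\gamma^9\otimes1$ anticommute, so their sum and difference are invertible. We can thus choose the ground state $\Omega_{ab}(e_9)$ of $\Theta(\gamma^9\otimes I_{ab})$ to have positive overlap with $\mathbf 1$. In particular it is even. Since $\Spin(8)$ has no nontrivial characters, this vector extends to a $\Spin(9)$-equivariant family $\Omega_{ab}(n)$, $n\in S^8$. The rotation by $\pi$ in the $(8,9)$-plane fixes $\mathbf 1$, and therefore
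\[
\Omega_{ab}(-n)=\Omega_{ba}(n).
\]
We set $\Omega_x=\bigotimes_{a<b}\Omega_{ab}\big((x_a-x_b)/|x_a-x_b|\big)$ and require $\langle\Omega_x,\Omega_X\rangle>0$. This definition does not depend on the order of the blocks. As $O(\fm)$ fixes $\mathbf 1$, the map $X\mapsto\Omega_X$ is equivariant under $G_\pi\times\Spin(9)$.

The leading normal parts of $Q$ and $H$ are
\begin{align*}
Q_0&=-i\sum_{e_\mu\in\fm^9}\hat c(e_\mu)\partial_{pe_\mu}+c(w_1),\qquad w_1=\sum_{i\ne j}\gamma^i\gamma^j\eps\otimes A_iY_j,\\
H_0&=-\sum_{e_\mu\in\fm^9}\partial_{pe_\mu}^2+\sum_{i<j}|A_iY_j-A_jY_i|^2+\Theta(A).
\end{align*}

\begin{lem}[Normal ground state]\label{l:osc}
Let $P_X$ be the projection onto $g_X\Omega_X$ in $L^2(N_x;\cF(\fm))$. Then
\[
\|Q_0\,g_X\Omega_X\|\le Cd^{-3/2}|F(X)|,\qquad H_0\ge d\,(1-P_X)-C|F(X)|/d .
\]
\end{lem}

\begin{proof}
It suffices to treat one pair $a<b$. Under the dilation $(X,Y)\mapsto(tX,t^{-1/2}Y)$, the operators $Q_0$ and $H_0$ scale as $t^{1/2}$ and $t$. So we may assume $|x_a-x_b|=1$.

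Write $\equiv$ for equality up to coefficients bounded by $C|F(X)|$. The operators $A_i$ and $\omega$ commute up to such errors. Hence $A^2\equiv-\omega^2$, $|A|\equiv\omega$ and $\cI\equiv A\omega^{-1}$. Since $\sum_jB_{ij}A_j=[\omega,A_i]\equiv0$, we have $Bp\equiv B\equiv p^TB$. Let $y=\sum_j\gamma^j\eps\otimes Y_j$ and $y'=\eps\otimes\sum_jA_jY_j$. Then $w_1=Ay-y'$ and
\[
\sum_i\gamma^i\eps\otimes(BY)_i=\omega y+A\omega^{-1}y'\equiv-\cI w_1 .
\]
Thus $Q_0g_X\Omega_X\equiv(c(w_1)-ic(\cI w_1))g_X\Omega_X$, which vanishes by \eqref{vac}.

Next, $(B^2)_{ij}\equiv\omega^2\delta_{ij}+A_iA_j$, so $|BY|^2\equiv\sum_{i<j}|A_iY_j-A_jY_i|^2$. Also $\tr B=8\tr\omega\equiv\frac12\tr|A|$. It follows that $\|H_0g_X\Omega_X\|\le C|F(X)|$. At $\xi=0$, the two lowest eigenvalues of $H_0$ are $0$ and $2$, and the first is simple. For small $\delta$ the second stays above $1$. Therefore the lowest eigenvalue is within $C|F(X)|$ of zero, and its eigenprojection is within $C|F(X)|$ of $P_X$. This gives the lower bound.
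\end{proof}

We now multiply $g_X$ by $\chi(|Y|)$ and normalize it again, keeping the same notation. On $T_\pi(R)$ this changes all quantities by less than any power of $1/R$. For a $G_\pi$-invariant $\varphi\in\cH(\fh)$, we define
\[
\boxed{(J_\pi\varphi)(X,Y)=g_X(Y)\,\varphi(X)\otimes\Omega_X}
\]
where $\max(1,|\xi|)<\delta d(x)$, and zero elsewhere. This is a partial isometry into $\cH(\fg)$. For $k=1$, we let $J_\pi$ be the identity. We write $J=J_\pi$ when $\pi$ is fixed.

Let $Q'$ be the supercharge of $\fh$. Its square is the sum of $-\Delta_x$ and the nonnegative Hamiltonians of the blocks $\su(n_a)$. So an estimate on $\cH(\su(n_a))$ can be applied in the variable $\xi_a$, with $\|Q'\varphi\|$ on the right-hand side.

\subsection{Large $R$ expansions}

\begin{lem}[Expansion formulae]\label{l:exp}
Let $\mathcal E=QJ-JQ'$. At each base point $X$ of $T_\pi(R)$, with $F=F(X)$,
\begin{align}
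\|\mathcal E\varphi\|_{L^2(N_x)}&\lesssim R^{-1}|\varphi|+R^{-3/2}\big(|F||\varphi|+|\nabla\varphi|\big),\label{E1}\\
|J^*\mathcal E\varphi|&\lesssim R^{-1-2\alpha}|F|^\alpha|\varphi|+R^{-5/2}\big(|\varphi|+|\nabla\varphi|\big).\label{E2}
\end{align}
\end{lem}

\begin{proof}
Insert \eqref{tau} into \eqref{Qslice}, and use $w(Z)=w(X)+w_1+w(Y)$. On $g_X\Omega_X$, the operators $Y$, $\partial_Y$ and $\nabla$ have sizes $O(R^{-1/2})$, $O(R^{1/2})$ and $O(R^{-1})$. The terms $\nabla_{e_\mu}\varphi$ and $w(X)$ give $JQ'\varphi$. Lemma \ref{l:osc} bounds the contribution of $Q_0$. All other terms are $O(R^{-1}|\varphi|+R^{-3/2}|\nabla\varphi|)$. This proves \eqref{E1}.

Since $g_X$ is real and $\cL_\tau$ is antisymmetric, $\int g_X\cL_\tau(g_X\phi)\,dY=\cL_{\bar\tau}\phi$ for every function $\phi$ of $X$. Here $\bar\tau$ is the average of the $X$-component of $\tau$ with weight $g_X^2$. This weight is even in $Y$, so $\bar\tau_\mu=(e_\mu)_\fh+O(R^{-3})$ and $\divv\bar\tau_\mu=O(R^{-4})$. Replacing $z_\mu$ by $z_\mu^0$ costs $O(R^{-5/2})$. In the state $\Omega_X$, terms that are odd in the fermions of $\fm$ have expectation zero, and $[c(u),c(f)]$ has expectation $2i\langle u,\cI f\rangle$. Consequently, up to the last term in \eqref{E2}, $J^*\mathcal E$ is multiplication by
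\begin{multline*}
U(X)=-i\sum_{e_\mu\in\fh^9}\langle\Omega_X,\partial_\mu\Omega_X\rangle\,\hat c(e_\mu)+c\Big(\int w(Y)_\fh\,g_X^2\,dY\Big)\\
+\frac12\sum_{e_\mu\in\fm^9}c\big([z_\mu^0,\cI u_\mu]_\fh\big),
\end{multline*}
where $u_\mu=\sum_i\gamma^i\eps\otimes(e_\mu)_i$. We have $|\nabla U|\lesssim R^{-2}$.

We claim that $U(X)=0$ if $F(X)=0$. By equivariance we may take $X$ diagonal. Then $\fm$ is a sum of planes, one for each pair of diagonal entries in different blocks. On such a plane $A_i=y_iI$, where $y\in\R^9$ is the difference of the two entries and $I=I_{ab}$. Choose an orthonormal basis $\{f\}$ of $\fm$ adapted to these planes, and let each $e_\mu\in\fm^9$ have a single nonzero component, equal to one of the $f$.

Then $z_\mu^0$ is a multiple of $If$, and $\cI u_\mu\in\R^{16}\otimes If$. So the third term vanishes. The weight $g_X^2$ is invariant under changing the sign of the $f$-components of all the $Y_i$ at once. Only brackets $[f,f]$ therefore survive in the second term, and it vanishes too.

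For the first term, let $\Omega(n)$ be the equivariant family for a single plane. The overlap $\langle\Omega(n),\Omega(n')\rangle$ is real, because some rotation exchanges $n$ and $n'$. It is positive for $n'$ near $n$. Hence, for diagonal $X$, the vector $\Omega_X$ is the product of the $\Omega(y/|y|)$. The one-form $\langle\Omega,d\Omega\rangle$ on $S^8$ is rotation invariant, and thus zero. So $\langle\Omega_X,d\Omega_X\rangle$ vanishes in the diagonal directions. It vanishes in the other directions of $\fh^9$ because it is invariant under the diagonal unitaries, which fix $X$. The claim follows.

The commuting tuples in $\fs^9$ form a cone, so one nearest to $\xi$ has norm at most $|\xi|$. Integrating $\nabla U$ along the segment to this tuple and using \eqref{loj}, we find $|U|\lesssim R^{-1-2\alpha}|F|^\alpha$.
\end{proof}

\section{Transfer from $\fg$ to $\fh$}\label{s:transfer}

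\begin{prop}\label{p:transfer}
There is $\beta\in(0,\alpha/8]$ such that the following holds for large $R$. If $u\in D(Q)$ is supported in $T_\pi(R)$, then for all $G_\pi$-invariant $\varphi\in D(Q')$,
\begin{equation}\label{t1}
|\langle Qu,J\varphi\rangle-\langle u,JQ'\varphi\rangle|\le CR^{-1-\alpha}\|u\|_Q\|\varphi\|_{Q'} .
\end{equation}
Furthermore, there is a $G_\pi$-invariant $v\in D(Q')$ with
\begin{gather}
\|J^*u-v\|\le CR^{-1}\|u\|_Q,\qquad \|Q'v\|\le\|Qu\|+CR^{-1}\|u\|_Q,\label{t2}\\
\|u-Jv\|^2\le CR^{\alpha/4}\big(R^{-1}\|Qu\|^2+R^{-3/2}\|u\|^2\big).\label{t3}
\end{gather}
\end{prop}

We will use a duality remark here and in Section \ref{s:conc}. Suppose that $Q'$ is self-adjoint and that $|\langle v_0,Q'\varphi\rangle|\le a_1\|\varphi\|+a_2\|Q'\varphi\|$ for all $\varphi\in D(Q')$. Extending this functional from the graph of $Q'$ by the Hahn--Banach theorem, we find $v$ with
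\begin{equation}\label{dual}
\|Q'v\|\le a_1,\qquad\|v_0-v\|\le a_2 .
\end{equation}
The other ingredient is the following lemma.

\begin{lem}[Normal excitations]\label{l:exc}
Let $\beta>0$ be small, $R$ large, and $\theta=\chi(R^{-1/2-\beta}|F|)$.
\begin{enumerate}[\rm(i)]
\item If $u$ is supported in $\{|Z|\le2R\}$, then
\[
\|Q(1-\theta)u\|+\|F(1-\theta)u\|\le C_\beta(\|Qu\|+R^{-1}\|u\|).
\]
\item If $u$ is supported in $T_\pi(R)$, then $\|(1-JJ^*)u\|^2\lesssim R^{-1}\|Qu\|^2+R^{-3/2}\|u\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Proposition \ref{p:transfer}]
The difference in \eqref{t1} equals
\[
\langle u,\mathcal E\varphi\rangle=\langle(1-JJ^*)u,\mathcal E\varphi\rangle+\langle J^*u,J^*\mathcal E\varphi\rangle .
\]
Only points with $|X|\le2R$ contribute. By \eqref{basic}, applied to $\chi(|X|/4R)\varphi$, the norms of $\nabla\varphi$ and $F\varphi$ on this set are at most $CR^{1/2}\|\varphi\|_{Q'}$. By Lemmas \ref{l:exp} and \ref{l:exc}, the two terms are $O(R^{-3/2})$ and $O(R^{-1-3\alpha/2})$ times $\|u\|_Q\|\varphi\|_{Q'}$. We now fix $\beta$ so small that the factors hidden here and in Lemma \ref{l:exc}(ii) are at most $CR^{\alpha/4}$. This gives \eqref{t1}. Then \eqref{dual} with $v_0=J^*u$ gives \eqref{t2}, and Lemma \ref{l:exc}(ii) gives \eqref{t3}.
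\end{proof}

\begin{proof}[Proof of Lemma \ref{l:exc}]
Let $f_n=1-\chi(2^nR^{-1/2-\beta}|F|)$, so that $f_0=1-\theta$. Since $|\nabla F|\le CR$, we have $|\nabla f_n|\le C_nR^{-2\beta}|F|f_{n+1}$. On the support of $f_n$, the function $|F|^2$ dominates $|Z|$ for large $R$. So \eqref{basic} gives
\[
\tfrac12\|Ff_nu\|\le\|Qf_nu\|\le\|Qu\|+C_nR^{-2\beta}\|Ff_{n+1}u\| .
\]
We iterate this at least $2/\beta$ times and then use $|F|\le CR^2$. This proves (i).

By (i), $\|(1-\theta)u\|\le CR^{-1/2}(\|Qu\|+R^{-1}\|u\|)$, and it suffices to prove (ii) for $\theta u$. So assume $|F(Z)|\le R^{1/2+\beta}$ on the support of $u$. For small $\delta$, the $\fm$-component of $F(Z)$ has norm at least $d|Y|/2$. Hence $|Y|\lesssim R^{-1/2}$ and $|F(X)|\lesssim R^{1/2}$ on the support. There,
\begin{align*}
W(Z)&=W(\xi)+\sum_{i<j}|A_iY_j-A_jY_i|^2+O(R^{-1/2}),\\
H_F(Z)&=H_F^{\fs}(\xi)+\Theta(A)+O(R^{-1/2}),
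\end{align*}
where the superscript refers to the algebra $\fs$. By \eqref{basic}, all first derivatives of $u$ have norm $O(R^{1/2})\|u\|_Q$. By \eqref{tau}, the derivative in a direction $v\in\fg^9$ differs from $(\nabla_{v_\fh}+\partial_{pv_\fm})u$ by $O(R^{-1})\|u\|_Q$ in norm. Dropping the derivatives in $x$, we obtain
\[
\|Qu\|^2\ge\langle u,H^{\fs}u\rangle+\langle u,H_0u\rangle-O(R^{-1/2})\|u\|_Q^2 .
\]
The operator $H^\fs$ is an average of squares, so it is nonnegative even on functions that are not invariant in $\xi$ alone. Lemma \ref{l:osc} now gives (ii).
\end{proof}

\section{Energy bounds}\label{s:energy}

We introduce the norms
\[
\|u\|_1=\|u\|+L\|Qu\|,\qquad\|u\|_+=\|u\|_1+L^{-1}\||Z|u\| .
\]
On $\cG$ we use the same norms with $Q'$ and $x$ in place of $Q$ and $Z$. The only obstacle to controlling them by $H_\lambda$ is the cubic term $M$, which has no sign.

\begin{lem}[Energy bounds]\label{l:energy}
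\leavevmode
\begin{enumerate}[\rm(i)]
\item If $R\ge1$ and $u$ is supported in $\{|Z|\le R\}$, then
\[
\int|M||u|^2\le C\big(\|u\|^2+R^{1/2-\alpha}\|Qu\|^2\big).
\]
\item For large $L$, we have $C^{-1}\|u\|_+\le\|(H_\lambda+1)^{1/2}u\|\le C\|u\|_+$, and the form domain of $H_\lambda$ is the set where $\|u\|_+$ is finite.
\end{enumerate}
\end{lem}

\begin{proof}
Since $M$ does not depend on the trace of $Z$, it suffices to prove (i) for $\su(N)$. We use induction on $N$, the case $N=1$ being trivial. By \eqref{ims} and \eqref{pu}, we may replace $u$ by $\chi_ju$ and $R$ by $R_j$, with $j\ge1$.

Where $|F|\ge R^{1/2+\beta}$, \eqref{loj} gives $|M|\le CR^{1/2-\alpha}|F|^2$, and Lemma \ref{l:exc}(i) applies. This takes care of the forbidden pieces. On the rest of the support, $|M|\le CR^{3/2-5\alpha/4}$. Write $u=(u-Jv)+Jv$ as in Proposition \ref{p:transfer}. By \eqref{t3}, the first part obeys the required bound. In the second part we may replace $v$ by $\chi(|X|/2R)v$. Since $[\fh,\fh]$ is orthogonal to $\fm$,
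\[
|M(Z)|\le\sum_a|M(\xi_a)|+CR|Y|^2 .
\]
The average of $R|Y|^2$ with weight $g_X^2$ is bounded, because $d\ge R/C$. The terms $|M(\xi_a)|$ are bounded by the induction hypothesis and \eqref{t2}. This proves (i).

The upper bound in (ii) follows from the second expression in \eqref{scaled}. By the first expression, the lower bound follows from
\begin{equation}\label{Msmall}
\int|M||u|^2\le o(1)\|u\|_+^2+C\|u\|^2\qquad(L\to\infty).
\end{equation}
Using \eqref{ims}, split $u$ into parts supported in $|Z|\le R$ and $|Z|\ge R/2$, with $R=L^{4+\alpha}$. For the inner part we use (i), since $R^{1/2-\alpha}=o(L^2)$. For the outer part, \eqref{loj} and Young's inequality give
\begin{equation}\label{Mpoint}
|M|\le C(L^2|Z|)^{-\alpha}\big(L^2|F|^2+L^{-2}|Z|^2\big).
\end{equation}
There $L^2|Z|\le L^{-2}|Z|^2$, so $L\|Fu\|\le C\|u\|_+$ by \eqref{basic}. This proves \eqref{Msmall}. The statement on the form domain follows, as $C_0^\infty$ is dense for $\|\cdot\|_+$ by cutting off and mollifying.
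\end{proof}

\section{Concentration bounds}\label{s:conc}

For $1\le\rho\le\ell$, let $\cB(\rho,\ell)$ be the set of $Z$ at distance more than $\rho$ from every commuting tuple with $d\ge\ell$. Outside this set, the eigenvalues form tight groups that are far from each other. Let $\Pi_n$ be the projection onto $\cK_n$.

\begin{prop}\label{p:hardy}
For every $n$, the following holds in $\cH(\su(n))$.
\begin{enumerate}[\rm(i)]
\item There is $R_0$ such that $\|Qu\|\ge\frac{13}4\||Z|^{-1}u\|$ for $u$ supported in $\{|Z|\ge R_0\}$.
\item The space $\cK_n$ is finite dimensional, $|Z|^2\Pi_n$ is bounded, and
\[
\|\langle Z\rangle^{-1}(1-\Pi_n)u\|\le C\|Qu\|.
\]
\item $\|1_{\cB(\rho,\ell)}u\|\le C(\rho^{-1/2}\|u\|+\ell\|Qu\|)$ for all $1\le\rho\le\ell$.
\end{enumerate}
\end{prop}

The induction step rests on two lemmas.

\begin{lem}\label{l:conc}
If Proposition \ref{p:hardy} holds for all $n<N$, then in $\cH(\su(N))$,
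\[
\|1_{\cB(\rho,\ell)}u\|\le C\big(\rho^{-1/2}\|u\|+\ell\|Qu\|+\ell\|\langle Z\rangle^{-1}u\|\big).
\]
\end{lem}

To state the second lemma, we choose
\begin{equation}\label{scales}
\sigma=\beta/4,\qquad\rho=L^{1/2},\qquad\ell=L^{1-\sigma},\qquad R=L^{1+\sigma},
\end{equation}
and define cutoffs on $\fh^9$ and on $T_\pi$ by
\begin{align*}
\zeta_\pi&=\big(1-\chi(d/2\ell)\big)\,\chi(2|x|/R)\,\chi(8|\xi|/\delta\ell),\\
\theta_\pi&=\big(1-\chi(d/\ell)\big)\,\chi(|x|/R)\,\chi(4|\xi|/\delta\ell)\,\chi(4|Y|/\delta\ell).
\end{align*}
For $k=1$ the first factors equal $1$. For large $L$, the function $\theta_\pi$ is supported in $T_\pi(R)$, has gradient at most $C/\ell$, and equals $1$ on the support of every $J_\pi\zeta_\pi\varphi$. By Lemma \ref{l:tube}(i), the $\theta_\pi$ have disjoint supports. Therefore
\begin{equation}\label{JL}
\boxed{J_L\varphi=\sum_\pi J_\pi\zeta_\pi\varphi_\pi,\qquad\varphi=(\varphi_\pi)\in\cG,}
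\end{equation}
is a contraction, and it commutes with rotations. On $\cG$, the operator $Q'$ is a free Dirac operator, with $\|Q'\varphi\|=\|\nabla_x\varphi\|$.

\begin{lem}\label{l:J}
Assume one of the following.
\begin{enumerate}[\rm(a)]
\item $\fg=\fu(N)$, and Proposition \ref{p:hardy} holds for $n\le N$.
\item $\fg=\su(N)$, Proposition \ref{p:hardy} holds for $n<N$, the partition $(N)$ is omitted from $\cG$, and $u$ is supported in $\{|Z|\ge L\}$.
\end{enumerate}
Then, for large $L$,
\begin{gather}
L\,|\langle Qu,J_L\varphi\rangle-\langle u,J_LQ'\varphi\rangle|\le CL^{-\sigma}\|u\|_1\|\varphi\|_1,\label{J1}\\
\|(1-J_LJ_L^*)u\|\le CL^{-\sigma}\|u\|_+,\label{J2}\\
\|(1-J_L^*J_L)\varphi\|\le CL^{-\sigma}\|\varphi\|_+,\label{J3}\\
\||Z-x|\,J_L\varphi\|\le C\|\varphi\|.\label{J4}
\end{gather}
\end{lem}

We first show how the lemmas close the induction.

\begin{proof}[Proof of Proposition \ref{p:hardy}]
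The case $n=1$ is trivial. Assume the proposition for $n<N$, and consider $\su(N)$.

Fix $K>1$, and let $u$ be supported in $L\le|Z|\le KL$. We claim that, uniformly in $u$,
\begin{equation}\label{annulus}
\|Qu\|\ge\big(\tfrac72-o(1)\big)\||Z|^{-1}u\|\qquad(L\to\infty).
\end{equation}
We may assume $\|u\|=1$ and $L\|Qu\|\le4$. By \eqref{J1} and \eqref{dual}, there is $\varphi\in\cG$ with $J_L^*u=\varphi+o(1)$ and $L\|Q'\varphi\|\le L\|Qu\|+o(1)$. By \eqref{J2}, $u=J_L\varphi+o(1)$. The function $f(Z)=\min(1,L/|Z|)$ has Lipschitz constant $1/L$. So by \eqref{J4},
\[
L\||Z|^{-1}u\|=\|fu\|\le\|f(x)\varphi\|+o(1)\le\tfrac27L\|\nabla_x\varphi\|+o(1).
\]
The last step is the Euclidean Hardy inequality on $\fz^9$, whose dimension is $9(k-1)\ge9$. Since the left-hand side is at least $1/K$, \eqref{annulus} follows. There is a partition of unity in $\log|Z|$, supported in such annuli, with $\sum|\nabla f_j|^2\le C(|Z|\log K)^{-2}$. Taking $K$ and then $R_0$ large in \eqref{ims}, we obtain (i).

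Part (i) implies
\begin{equation}\label{fred}
\|\langle Z\rangle^{-1}u\|\le C\big(\|Qu\|+\|1_{|Z|\le2R_0}u\|\big).
\end{equation}
By \eqref{basic} and Rellich's theorem, $\cK_N$ is finite dimensional. Suppose that $u$ is invariant, $Qu=0$, and $\langle Z\rangle^{-1}u\in L^2$. Let $f=(1-\chi(|Z|/2R_0))\min(|Z|^3,t)$. We apply (i) to $\chi(|Z|/r)fu$ and let $r\to\infty$. Since $|\nabla f|\le3f/|Z|$ for $|Z|\ge2R_0$, we get
\[
\big(\tfrac{13}4-3\big)\||Z|^{-1}fu\|\le C\|1_{|Z|\le2R_0}u\|,
\]
uniformly in $t$. Hence $|Z|^2u\in L^2$ and $u\in\cK_N$.

If the inequality in (ii) failed, there would be $u_j\perp\cK_N$ with $\|\langle Z\rangle^{-1}u_j\|=1$ and $Qu_j\to0$. A subsequence converges weakly in this weighted norm, and locally in $L^2$, to some $u$. By \eqref{fred}, $u\ne0$, and by the last paragraph, $u\in\cK_N$. Since $\langle Z\rangle u\in L^2$, we get $\|u\|^2=\lim\langle u,u_j\rangle=0$, a contradiction. This proves (ii).

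For (iii), note that $|Z|>\rho$ on $\cB(\rho,\ell)$, so $\Pi_Nu$ contributes at most $C\rho^{-2}\|u\|$. To $(1-\Pi_N)u$ we apply Lemma \ref{l:conc} and (ii).
\end{proof}

It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma \ref{l:conc}]
We may assume $\rho\ge2N$. Let $u_j=\chi_ju$, and let $C_1$ be a large constant. The piece $u_0$ and the pieces with $R_j\le C_1\ell$ are together bounded by the last term. For a forbidden piece, $\|u_j\|\le C\|Qu_j\|$ by \eqref{basic}. For any other piece, Proposition \ref{p:transfer} gives $v$ with
\[
\|u_j-Jv\|\le C(\|Qu_j\|+\rho^{-1/2}\|u_j\|),\qquad\|Q'v\|\le C(\|Qu_j\|+R_j^{-1}\|u_j\|).
\]
Let $Z$ be in the supports of both $u_j$ and $Jv$, so that $|Y|\le1$ and $d\ge C_1\ell/C$. Suppose that no block $\xi_a$ lies in its own set $\cB(\rho/2N,\ell)$. Then $Z$ is within $\rho$ of a commuting tuple $x+\xi'$ whose distinct eigenvalues inside each block are at least $\ell$ apart. Its eigenvalues in different blocks are at least $d-2(\delta d+\rho)\ge\ell$ apart. Thus $Z\notin\cB(\rho,\ell)$. Applying Proposition \ref{p:hardy}(iii) to $v$ in each block, we find
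\[
\|1_{\cB(\rho,\ell)}u_j\|\le C\big(\rho^{-1/2}\|u_j\|+\ell\|Qu_j\|+\ell R_j^{-1}\|u_j\|\big).
\]
We sum the squares using \eqref{ims} and \eqref{pu}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:J}]
Let $\cB=\cB(\rho,4\ell)$, with the scales \eqref{scales}. Membership in $\cB$ depends only on the traceless part of $Z$. By Proposition \ref{p:hardy}(iii) in case (a), and by Lemma \ref{l:conc} in case (b),
\begin{equation}\label{bad}
\|1_\cB u\|\le CL^{-\sigma}\|u\|_1 .
\end{equation}
For $\varphi\in\cG_\pi$, Proposition \ref{p:hardy}(ii) and the Hardy inequality in $\R^9$ give
\begin{equation}\label{phi}
\||\xi|^2\varphi\|\le C\|\varphi\|,\qquad\|d^{-1}\varphi\|\le CL^{-1}\|\varphi\|_1 .
\end{equation}
The first bound proves \eqref{J4}, since $|Y|\le1$. Let $\Pi=\prod_a\Pi_{n_a}$. Then $J_L^*J_L=\Pi\zeta_\pi^2$ on $\cG_\pi$, and
\[
\|(1-\zeta_\pi^2)\varphi\|\le C\big(\ell\|d^{-1}\varphi\|+R^{-1}\||x|\varphi\|+\ell^{-2}\|\varphi\|\big).
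\]
This proves \eqref{J3}.

To prove \eqref{J1}, we apply \eqref{t1} to $\theta_\pi u$ and $\zeta_\pi\varphi_\pi$. (For $k=1$, Proposition \ref{p:transfer} is trivial.) The error is acceptable, and it remains to bound
\[
L\,|\langle u,J_\pi\hat c(\nabla\zeta_\pi)\varphi_\pi\rangle| .
\]
The cutoffs in $|x|$ and $|\xi|$ contribute at most $CL(R^{-1}+\ell^{-3})\|u\|\|\varphi\|$. The derivative of the cutoff in $d$ is bounded by $C/d$ and supported where $\ell\le d\le2\ell$. By Lemma \ref{l:tube}(i), the corresponding points $Z$ belong to $\cB$. So this term is at most $CL\|1_\cB u\|\|d^{-1}\varphi_\pi\|$, and \eqref{J1} follows from \eqref{bad} and \eqref{phi}.

We finally prove \eqref{J2}. Write $\approx$ for equality up to $CL^{-\sigma}\|u\|_+$ in norm. Let $\mathcal A$ be the set of $Z\notin\cB$ with $|Z|\le R/4$. By \eqref{bad}, $u\approx1_{\mathcal A}u$. A point of $\mathcal A$ is within $\rho$ of a point with $d\ge4\ell$ in some $\Sigma_\pi$. By the pairing of eigenvalues in the proof of Lemma \ref{l:tube}, it has a nearest point in $\Sigma_\pi$, at which $d\ge3\ell$. So it lies in $T_\pi$, with $|\xi|,|Y|\le\rho$ and $\zeta_\pi=\theta_\pi=1$. Hence $u\approx\sum_\pi\theta_\pi u$.

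Proposition \ref{p:transfer} gives $v_\pi\approx J_\pi^*\theta_\pi u$ such that
\[
\theta_\pi u\approx J_\pi v_\pi,\qquad\|Q'v_\pi\|\le C\ell^{-1}\|u\|_+,\qquad v_\pi\approx1_{\{|\xi|\le\rho,\ \zeta_\pi=1\}}v_\pi .
\]
For the last relation we used that $J_\pi$ commutes with functions of $X$. Splitting at $|\xi_a|=\rho$ and using Proposition \ref{p:hardy}(ii), we obtain
\[
\|(1-\Pi_{n_a})v_\pi\|\le C\rho\|Q'v_\pi\|+\|1_{|\xi_a|>\rho}v_\pi\|+C\rho^{-2}\|v_\pi\|\le CL^{-\sigma}\|u\|_+ .
\]
Thus $\varphi_\pi=\Pi v_\pi\in\cG_\pi$ satisfies $v_\pi\approx\varphi_\pi\approx\zeta_\pi\varphi_\pi$. Consequently $u\approx J_L\varphi$ and $J_L^*J_L\varphi\approx\varphi$, which gives $J_LJ_L^*u\approx u$.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:index}}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The spaces $\cK_n$ are finite dimensional by Proposition \ref{p:hardy}, and case (a) of Lemma \ref{l:J} applies. We dilate the variable $x$ in $\cG$, but not $\xi$, so that
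\[
H_\infty=\frac1{16}\sum_\eps(D_\eps')^2,\qquad D_\eps'=LQ_\eps'+L^{-1}b_\eps(x).
\]
The map $J_\lambda$ is $J_L$ with both dilations undone. It does not depend on $\eps$. By \eqref{J4}, the operators $b_\eps(Z)J_L-J_Lb_\eps(x)$ and $|Z|J_L-J_L|x|$ are bounded uniformly in $L$. So \eqref{J1} gives
\begin{equation}\label{D}
|\langle D_\eps u,J_L\varphi\rangle-\langle u,J_LD_\eps'\varphi\rangle|\le CL^{-\sigma}\|u\|_+\|\varphi\|_+ .
\end{equation}

To pass from the supercharges to the Hamiltonians, we insert an energy cutoff. Let $\eta=L^{-\sigma/2}$ and $f=\chi(\eta LH^{1/2})$. This operator is a smooth function of each $Q_\eps$. We have
\begin{equation}\label{cut}
\begin{gathered}
L\|(Q_\eps fJ_L-fJ_LQ_\eps')\varphi\|+\|(1-f)J_L\varphi\|\le C\eta\|\varphi\|_1,\\
\|[f,|Z|]\|\le C\eta L .
\end{gathered}
\end{equation}
The first line follows by duality from \eqref{J1}, with $u$ replaced by $fu$ and by $(LQ_\eps)^{-1}(1-f)u$. The second follows from $\|[e^{isQ_\eps},|Z|]\|\le|s|$ and the Fourier inversion formula.

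Let $\|(H_\infty+1)\varphi\|=1$. As $H_\infty$ is a harmonic oscillator, the vectors $\varphi$, $LQ_\eps'\varphi$, $L^{-1}|x|\varphi$ and $D_\eps'\varphi$ are bounded in the norm $\|\cdot\|_+$, uniformly in $L$. So \eqref{cut} gives
\[
L\|Q_\eps fJ_L\varphi-J_LQ_\eps'\varphi\|+L^{-1}\||Z|(1-f)J_L\varphi\|\le C\eta .
\]
Hence $fJ_L\varphi$ is in the form domain of $H_\lambda$, and $\|D_\eps fJ_L\varphi-J_LD_\eps'\varphi\|\le C\eta$.

Let $\|\psi\|=1$ and $u=(H_\lambda+1)^{-1}\psi$. By Lemma \ref{l:energy}, $\|u\|_+\le C$. Using \eqref{D} with $D_\eps'\varphi$ in place of $\varphi$, we find, up to errors bounded by $C\eta$,
\[
\begin{split}
\langle\psi,J_L\varphi\rangle&\approx\langle u,fJ_L\varphi\rangle+\frac1{16}\sum_\eps\langle D_\eps u,D_\eps fJ_L\varphi\rangle\\
&\approx\langle u,J_L\varphi\rangle+\frac1{16}\sum_\eps\langle D_\eps u,J_LD_\eps'\varphi\rangle\approx\langle u,J_L(H_\infty+1)\varphi\rangle .
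\end{split}
\]
Write $\mathcal R_\lambda=(H_\lambda+1)^{-1}$ and $\mathcal R_\infty=(H_\infty+1)^{-1}$. We have shown that
\begin{equation}\label{res}
\|\mathcal R_\lambda J_L-J_L\mathcal R_\infty\|\le C\eta .
\end{equation}
By \eqref{J2} and Lemma \ref{l:energy}, $\|\mathcal R_\lambda(1-J_LJ_L^*)\|\le C\eta$. Together with \eqref{J3}, this proves \eqref{main} with $\kappa=\sigma/3$.

Since $H\ge-\Delta-C|Z|$, Lemma \ref{l:energy} gives
\begin{equation}\label{weyl}
H_\lambda\ge C^{-1}(-L^2\Delta+L^{-2}|Z|^2)-C\lambda^4 .
\end{equation}
In particular $\mathcal R_\lambda$ is compact. The operator $J_L\mathcal R_\infty J_L^*$ has the same nonzero eigenvalues as $\mathcal R_\infty^{1/2}J_L^*J_L\mathcal R_\infty^{1/2}$, which is within $C\eta$ of $\mathcal R_\infty$. So (i) follows from the min-max principle.

By \eqref{res}, the derivative in $s$ of $e^{-i(t-s)H_\lambda}\mathcal R_\lambda J_L\mathcal R_\infty e^{-isH_\infty}$ has norm at most $C\eta$. We integrate it from $0$ to $t$, and replace $\mathcal R_\lambda J_L\mathcal R_\infty$ by $J_L\mathcal R_\infty^2$ at both ends. This proves (ii).

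For (iii) we need a lower bound on the eigenvalues that is uniform in $\lambda$. By \eqref{weyl}, by (i), and by counting oscillator states,
\[
E_j(\lambda)\ge C^{-1}j^{1/(9N^2)}-C\lambda^4,\qquad E_j(\lambda)+1\ge C^{-1}\min\big(j^{1/(9N)},\lambda^\kappa\big).
\]
When the minimum is $\lambda^\kappa$, we use $\lambda^4\le C(E_j(\lambda)+1)^{4/\kappa}$ in the first inequality. In both cases, $E_j(\lambda)+1\ge C^{-1}j^{q}$ for some $q>0$ independent of $\lambda$, and the same holds for $E_j$. By (i) and the mean value theorem in the variable $(E+1)^{-1}$,
\[
|e^{-tE_j(\lambda)}-e^{-tE_j}|\le C_t\lambda^{-\kappa}e^{-tj^q/C}.
\]
Summing over $j$ gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:index}]
Fix the charges $\nu$, and let $\bar\nu=\nu_1+\nu_2+\nu_3$. By \eqref{alg}, on this sector
\[
D_\eps^2=H_\lambda+2\Lambda_0-2\bar\nu\ge\tfrac12H_\lambda-2\bar\nu .
\]
By \eqref{Mpoint} and \eqref{basic}, $M$ is infinitesimally form bounded with respect to $H+|Z|^2$. So the forms \eqref{scaled} have a common domain for all $\lambda>0$, and the forms of $H_\lambda+1$ for nearby couplings differ by a factor close to one. It follows that the heat traces are finite and continuous in $\lambda$, in each sector of the angular momenta. By Theorem \ref{t:main}, $\Tr e^{-H_\lambda/4}$ remains bounded as $\lambda\to\infty$.

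The odd operator $D_\eps$ pairs the even and odd states on which it does not vanish, and the parity is $e^{2\pi i\Lambda_0}$. Hence the coefficient of $y^\nu$ in $\Ind_N$ is the supertrace of $e^{-D_\eps^2}$, namely
\[
\sum_{j\in\frac12\mathbb Z}(-1)^{2j}e^{2\bar\nu-2j}\Tr_{\nu,j}e^{-H_\lambda},
\]
where $\Tr_{\nu,j}$ is the trace over the part of the sector with $\Lambda_0=j$. Since $H_\lambda\ge4|j|$ there, the $j$th term is at most $e^{2\bar\nu-|j|}\Tr e^{-H_\lambda/4}$ in absolute value. So the sum is continuous in $\lambda$. Being an integer, it is constant.

As $J_\lambda$ commutes with rotations, Theorem \ref{t:main}(iii) holds for each $\Tr_{\nu,j}$, with the same proof. By dominated convergence, we may therefore replace $H_\lambda$ by $H_\infty$ in the sum. Thus $1+\sum_Np^N\Ind_N(y)$ is the graded character of the Fock space over a one-particle space whose graded character is $\sum_n\iota_np^n\Ind_1(y)$. This is the stated exponential.
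\end{proof}

\end{document}
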